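\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\title[Finite size correction in random assignment]{The Finite Size Correction for the Random Assignment Problem in Every Pseudo-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the correction of relative order $1/n$ to the expected optimum of the random assignment problem, in every pseudo-dimension $d>0$. For uniform costs this confirms the value $\zeta(2)-(1+2\zeta(3))/n+o(1/n)$ predicted by Parisi and Rati\'eville. For general $d$ the coefficient contains a term which is absent from the published replica formula, and we show that this term is nonzero for all large $d$.
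\end{abstract}
\maketitle

\section{Introduction}

The papers \cite{MP85,MP87} of M\'ezard and Parisi made two kinds of predictions about random matchings. The first concerns the limit of the optimal cost, and has since been proved. The second concerns the leading correction at finite size. For the assignment problem this has been confirmed, to our knowledge, only for exponential costs, where an exact formula is available.

Recall that the random assignment problem asks for
\begin{equation}
A_n=\min_{\pi}\sum_{i=1}^n W_{i,\pi(i)},
\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,n\}$ and the costs $W_{i,j}\ge0$ are independent with distribution function $F$. One says that $F$ has pseudo-dimension $d$ if $F(x)\sim x^d$ as $x\downarrow0$. In that case $A_n/n^{1-1/d}$ converges to a constant $L_d$. Aldous \cite{Aldous} proved that $L_1=\zeta(2)$. Convergence is due to W\"astlund \cite{Wastlund} for $d>1$ and to Larsson \cite{Larsson} for $d<1$, and Salez \cite{Salez} completed the identification of $L_d$ for $d>1$.

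The correction was first computed with replicas in \cite{MP87}. Parisi and Rati\'eville \cite{PR} repaired that computation, and obtained for uniform costs on $[0,1]$
\begin{equation}\label{E:PR}
\E A_n=\zeta(2)-\frac{1+2\zeta(3)}{n}+o\Big(\frac1n\Big).
\end{equation}
Caracciolo, D'Achille, Malatesta and Sicuro \cite{CDMS} extended the prediction to all $d>0$. The problem we address is whether these formulas are correct. We prove \eqref{E:PR}, and we find the coefficient of $1/n$ for every $d$. It equals the value given in \cite{CDMS} plus a remainder, which vanishes at $d=1$ and is strictly negative when $d$ is large.

The proof is a cavity computation. When one row is removed, the other rows put a price on each column. The probabilities with which the missing row chooses the columns at these prices have an exact law, which does not depend on $F$. The prices can then be recovered from a pair of self-consistent equations. We linearize these equations, and the correction comes out of the first two moments of their source term.

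Section 2 contains the statements and Section 3 the tools. The prices are analyzed in Section 4. In Section 5 we compute the correction, first for Weibull costs and then for general ones.

The closest rigorous work is that of Mordant \cite{Mordant}, who proves a central limit theorem for $A_n$ with uniform costs. He obtains an exact density for the dual variables by summing over spanning trees, and Lemma \ref{L:exact} below uses a change of variables of the same type. His theorem concerns the scale $n^{-1/2}$ and $d=1$. Spanning trees attached to the assignment problem are also studied in \cite{CSS}, and Dirichlet laws like the one in Lemma \ref{L:exact} occur in Dempster's model for categorical data \cite{Dempster}. The positive temperature problem in pseudo-dimension $d$ is treated in \cite{Shkrob}.

\section{Notation and Results}

The letters $c,C$ denote positive constants which do not depend on $n$, and $n$ is always large. We write $u\prec v$, or $u=O_\prec(v)$, if $|u|\le C(\log n)^Cv$. Integrals without limits are over $\R$.

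Let $H(x)=x_+^d$. Let $h(x)=dx^{d-1}$ for $x>0$ and $h(x)=0$ otherwise, and put
\[
Ku(t)=\int h(t+b)u(b)\,db .
\]
If $u(b)=\Pp(Y>b)$, then $Ku(t)=\E H(t+Y)$. The M\'ezard--Parisi equation is
\begin{equation}\label{E:MP}
G=K(e^{-G}),\qquad G:\R\to[0,\infty)\text{ nondecreasing}.
\end{equation}
It has exactly one solution. This is known for $d>1$ \cite{Salez}, and we prove it below for all $d$. Put $D=e^{-G}$, and let $X,X'$ be independent with $\Pp(X>t)=\Pp(X'>t)=D(t)$. Set
\begin{equation}
L_d=d\int GD,\qquad \mu_s=\frac{\E(X+X')_+^{d+s+1}}{d+s+1}.
\end{equation}

Let $\HH=L^2(D(t)\,dt)$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Let $\HH_0$ be the orthogonal complement of $G'$, and let $\Pi$ be the projection onto it. The linearization of \eqref{E:MP} is governed by the operator
\[
Qf=K(Df).
\]
We shall see that $QG'=G'$ and that $Q$ is a strict contraction on $\HH_0$. Thus $B=(1-Q^2)^{-1}$ is bounded on $\HH_0$. The functions
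\begin{equation}\label{E:psi}
\psi_x(t)=H(t+x)-G(t)-(G(x)-1)\,QG(t),\qquad x\in\R,
\end{equation}
belong to $\HH_0$, and we define
\begin{equation}\label{E:kappa}
R_d=\frac12\Big(\E\langle\psi_X,B\psi_X\rangle-\|\Pi G\|^2\Big),\qquad
\kappa_d=-\frac1{2\|G'\|^2}+R_d .
\end{equation}

The following result is the benchmark. We use it only to evaluate $R_1$.

\begin{theorem}[Parisi's formula \cite{LW,NPS}]\label{T:Parisi}
If $F(x)=1-e^{-x}$, then $\E A_n=\sum_{k=1}^nk^{-2}$.
\end{theorem}

Its counterpart in pseudo-dimension $d$ is as follows.

\begin{theorem}[Weibull Costs]\label{T:Weibull}
Let $d>0$ and $F(x)=1-e^{-x^d}$. Then
\[
\E A_n=n^{1-1/d}\Big(L_d+\frac{\kappa_d}{n}+O_\prec(n^{-5/4})\Big).
\]
\end{theorem}

\begin{theorem}[General Costs]\label{T:general}
Let $d,s>0$ and $a\in\R$. Suppose that the costs have finite mean and that
\[
-\log(1-F(x))=x^d\big(1+(a+o(1))x^s\big)\qquad\text{as }x\downarrow0 .
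\]
Then
\[
\E A_n=n^{1-1/d}\Big(L_d+\frac{\kappa_d}n-\frac{a\mu_s+o(1)}{n^{s/d}}+O_\prec(n^{-5/4})\Big).
\]
\end{theorem}

For $s\ge d$ this gives the expansion through relative order $1/n$. For $s<d$ and $a\ne0$ it gives the leading correction.

\begin{theorem}[The Remainder]\label{T:R}
We have $R_1=0$ and
\[
\lim_{d\to\infty}d^3R_d=-(\zeta(2)-1)(2-\zeta(2))<0 .
\]
\end{theorem}

\begin{corollary}\label{C:main}
If $F(x)=x^d$ on $[0,1]$, then
\[
\E A_n=n^{1-1/d}\Big(L_d+\frac1n\Big(R_d-\frac1{2\|G'\|^2}-\frac{\mu_d}2\Big)+o\Big(\frac1n\Big)\Big).
\]
In particular \eqref{E:PR} holds for uniform costs.
\end{corollary}

\begin{remark}
For this law, \cite[Eq.~(13)]{CDMS} is the same formula with $R_d$ deleted. To compare the two, put $r=d-1$ and $\lambda=\Gamma(d+1)^{1/d}$. In the notation of that paper, $\hat G_r(l)=G(l/\lambda)$ and
\[
J_r^{(r+3)}=\frac{\|G'\|^2}{\lambda},\qquad
J_r^{(0)}=\lambda\int G(t)G(-t)\,dt=\frac{\lambda\,\Gamma(d+1)^2\mu_d}{\Gamma(2d+1)} .
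\]
Their terms (13c) and (13d) then become $-\mu_d/(2n)$ and $-1/(2n\|G'\|^2)$. So the prediction is true for $d=1$ and false for all large $d$.

The likely source of the discrepancy is the contribution of the nonzero modes of the replica Hessian. It is computed to be zero for $d=1$ in \cite[Appendix A.1]{PR}, by means of explicit eigenfunctions, and it is not retained in \cite{CDMS}. We do not know whether $R_d\ne0$ for every $d\ne1$.
\end{remark}

\section{Preliminaries}

Our main tool replaces the $n\times n$ problem by a problem about one row $W=(W_1,\dots,W_n)$. For a probability vector $p$, let $T(p)$ be the infimum of $\E W_J$ over all couplings of $W$ with an index $J$ of law $p$. For every $b\in\R^n$,
\begin{equation}\label{E:dual}
T(p)\ge\E\min_j(W_j-b_j)+p\cdot b .
\end{equation}
If $F$ is continuous, let $p(b)$ be the law of the index attaining this minimum. Equality holds in \eqref{E:dual} when $p=p(b)$.

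\begin{lemma}\label{L:exact}
Let $F$ have finite mean, and let $P$ be uniform on the simplex of probability vectors in $\R^n$. Then $\E A_n=n\,\E T(P)$.
\end{lemma}

\begin{proof}
Adding independent $N(0,\varepsilon^2)$ variables to the costs changes each side by at most $n^2\varepsilon$. So we may assume that $F$ has a bounded, continuous, positive density $F'$ on $\R$. We take $n\ge2$, and identify price vectors which differ by a constant.

Let $-\beta_j$ be the least cost of assigning the first $n-1$ rows to the columns other than $j$. In the optimal assignment the last row takes the column which minimizes $W_{n,j}-\beta_j$. The last row is independent of $\beta$, so symmetry between the rows gives $\E A_n=n\,\E T(p(\beta))$. We must show that $p(\beta)$ is uniform.

Given $b$, call an entry $(i,j)$ with $i<n$ tight if $j$ minimizes $W_{i,j}-b_j$. Call $b$ a tree vector if each of these rows has exactly two tight entries, and the resulting $n-1$ pairs of columns form a spanning tree. We claim that, almost surely, $\beta$ is the only tree vector.

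Suppose that $b$ is a tree vector. Orienting the tree away from $j$ assigns the rows to the columns other than $j$ through tight entries. This assignment is optimal, and its cost is a constant minus $b_j$. Hence $b=\beta$.

To find a tree vector, maximize the concave function
\[
\sum_{i<n}\min_j(W_{i,j}-b_j)+\frac{n-1}n\sum_jb_j ,
\]
which is coercive modulo constants. At a maximizer there is a nonnegative matrix, supported on the tight entries, with row sums $1$ and column sums $(n-1)/n$. A component of the bipartite graph of tight entries with $k$ columns must therefore have $k(n-1)/n$ rows. This forces $k=n$, so the graph is connected. Almost surely it has no cycle, since an alternating sum of costs would vanish along one. It thus has $2n-2$ edges. Each row has at least two of them because $1>(n-1)/n$, and so each row has exactly two. This proves the claim.

Now fix $b_n=0$ and put
\[
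\omega_{jk}(b)=\int F'(t+b_j)F'(t+b_k)\prod_{l\ne j,k}\big(1-F(t+b_l)\big)\,dt>0 .
\]
Fix a spanning tree whose edges $\{j_i,k_i\}$ are labelled by the rows. The substitution $W_{i,j_i}=t_i+b_{j_i}$, $W_{i,k_i}=t_i+b_{k_i}$ has Jacobian $\pm1$. So this labelled tree contributes $\prod_i\omega_{j_ik_i}(b)$ to the density of $\beta$. By the matrix-tree theorem, that density is $(n-1)!\det\mathcal L(b)$, where $\mathcal L(b)$ is the Laplacian with weights $\omega_{jk}(b)$ and with its last row and column deleted.

On the other hand,
\[
p_j(b)=\int F'(t+b_j)\prod_{l\ne j}\big(1-F(t+b_l)\big)\,dt,
\]
so $\partial p_j/\partial b_k=-\omega_{jk}$ for $k\ne j$. As is familiar in semi-discrete transport \cite{KMT}, $\mathcal L(b)$ is therefore the Jacobian matrix of $(b_j)_{j<n}\mapsto(p_j(b))_{j<n}$. It is positive definite, so this map is a diffeomorphism onto its image. Hence $p(\beta)$ has density $(n-1)!$ on a subset of the simplex. The simplex has volume $1/(n-1)!$, so $p(\beta)$ is uniform.
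\end{proof}

We turn to \eqref{E:MP}. Existence of a solution is proved in the Appendix. Until uniqueness is obtained in Section 4, $G$ denotes any solution.

\begin{lemma}\label{L:G}
The function $G$ is an increasing, absolutely continuous bijection from $\R$ onto $(0,\infty)$. Moreover $0<G'\le C(1+G)$, and for $t\ge1$
\begin{equation}\label{E:tails}
ct^d\le G(t)\le Ct^d,\qquad G(-t)\le Ce^{-ct^d}.
\end{equation}
\end{lemma}

\begin{proof}
We have $G(t)=\int_0^\infty h(x)D(x-t)\,dx<\infty$. This forces $D(+\infty)=0$, and then $G(-\infty)=0$. So $X$ is well defined and $G(t)=\E H(t+X)$. Consequently $G$ is absolutely continuous, with $G'(t)=\E h(t+X)$. This is positive because $X$ is unbounded above. The bounds on $G(t)$ follow from $\Pp(X>0)>0$ and $\E X_+^d=G(0)<\infty$. The bound on $G(-t)$ then follows from the first formula of the proof.

Let $\varrho=G'D$ be the density of $X$, and let $\delta=2^{-1/d}$. Since $h\le(d/\delta)H$ on $(\delta,\infty)$,
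\begin{equation}\label{E:Gprime}
G'(t)\le\int_0^\delta h(x)\varrho(x-t)\,dx+\frac d\delta G(t).
\end{equation}
Multiply by $D$, and use $D\le1$, $GD\le1$ and $\int_0^\delta h=1/2$. We find that $q=(\varrho-2d/\delta)_+$ satisfies $q(t)\le\int_0^\delta h(x)q(x-t)\,dx$. Integration gives $\int q\le\frac12\int q$, so $q=0$. Thus $\varrho$ is bounded, and \eqref{E:Gprime} gives the bound on $G'$.
\end{proof}

In particular $G,G'\in\HH$, and $G(X)$ is a standard exponential variable. We shall use the consequence
\begin{equation}\label{E:cov}
\E\big[(G(X)-1)\one_{\{X>b\}}\big]=G(b)D(b).
\end{equation}

\begin{lemma}\label{L:Q}
The operator $Q$ is compact and self-adjoint on $\HH$. We have $QG'=G'$, and $Q$ has norm less than $1$ on $\HH_0$.
\end{lemma}

\begin{proof}
The operator is unitarily equivalent to the kernel $h(t+b)\sqrt{D(t)D(b)}$ on $L^2(\R)$. The part with $t+b<\delta$ has norm at most $\delta^d$. The rest is Hilbert--Schmidt by \eqref{E:tails}, because $\max(t,b)\ge(|t|+|b|)/2$ when $t+b>0$. So $Q$ is compact.

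The identity $QG'=G'$ is the formula $G'(t)=\E h(t+X)$. It gives, for $f=\varphi G'$,
\[
\|f\|^2\mp\langle f,Qf\rangle=\frac12\iint h(t+b)\varrho(t)\varrho(b)\big(\varphi(t)\mp\varphi(b)\big)^2dt\,db .
\]
Hence $\|Q\|\le1$. If $Qf=\pm f$, then $\varphi(t)=\pm\varphi(b)$ almost everywhere on $\{t+b>0\}$. So $\varphi$ is constant, and it is zero in the case of the minus sign. Compactness finishes the proof.
\end{proof}

Note that $\langle H(\cdot+x),G'\rangle=G(x)$ and $\langle QG,G'\rangle=\langle G,G'\rangle=1$. Therefore $\psi_x\in\HH_0$, as asserted in Section 2. By \eqref{E:cov}, $QG(t)=\E[(G(X)-1)H(t+X)]$. So $\psi_X(t)$ is the residual of $H(t+X)$ after linear regression on $G(X)$, and
\begin{equation}\label{E:orth}
\E\psi_X=0,\qquad \E[(G(X)-1)\psi_X]=0 .
\end{equation}

We now fix the setting for Weibull costs. Put $\xi_j=nP_j$, $\tau=n^{1/d}T(P)$ and $w_j=n^{1/d}W_j$. Then $\Pp(w_j>x)=e^{-H(x)/n}$, and Lemma \ref{L:exact} reads
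\begin{equation}\label{E:start}
\E A_n=n^{1-1/d}\,\E\tau .
\end{equation}
For $b\in\R^n$ let
\[
G_b(t)=\frac1n\sum_jH(t+b_j),\qquad \tilde G_b=K(e^{-G_b}).
\]
The variable $\min_j(w_j-b_j)$ has tail $e^{-G_b}$, and the minimum is attained at $j$ with probability $\tilde G_b(b_j)/n$. The function $\tilde G_b$ is continuous and strictly increasing.

When all $p_j>0$, the right side of \eqref{E:dual} is concave, differentiable and coercive modulo constants. Take $p=P$, and from now on let $\beta$ be a maximizer, in the scaled units. Then
\begin{equation}\label{E:beta}
\tilde G_\beta(\beta_j)=\xi_j,\qquad
\tau=\int\big(e^{-G_\beta(t)}-\one_{\{t<0\}}\big)dt+\frac1n\sum_j\xi_j\beta_j .
\end{equation}
We shall compare $\beta$ with the vector $x$ given by $x_j=G^{-1}(\xi_j)$.

Let $N(y)=\frac1n\#\{j:\xi_j>y\}$ and $\nu(y)=N(y)-e^{-y}$ for $y\ge0$. Fix $M>6+1/d$. Let $\EE$ be the event that $n^{-M}\le\xi_j\le M\log n$ for all $j$, and that for all $y,z\ge0$
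\begin{equation}\label{E:good}
|\nu(y)|\le\frac{C\log n}{\sqrt n},\qquad
|\nu(y)-\nu(z)|\le\frac{C\log n}{\sqrt n}\big(|y-z|+n^{-1/2}\big)^{1/2}.
\end{equation}
For a suitable $C$ we have $\Pp(\EE^c)=O(n^{1-M})$. Indeed, $\xi_j=E_j/\bar E$, where the $E_j$ are independent standard exponentials with average $\bar E$. For the $E_j$, the bounds \eqref{E:good} follow from Bernstein's inequality and a union bound over a grid of mesh $1/n$. Dividing by $\bar E$ rescales the argument and adds the function $e^{-y\bar E}-e^{-y}$. This function and its derivative are $O(|\bar E-1|)$.

Let $\Lambda=(C_0\log n)^{1/d}$ and $I=[-\Lambda,\Lambda]$, where $C_0$ is a large constant. By \eqref{E:tails}, $|x_j|\le\Lambda/2$ on $\EE$. For $1/n\le\varepsilon\le1$, call a function $u$ \emph{$\varepsilon$-small} if
\[
u\prec\varepsilon\ \text{ on }(-\infty,\Lambda],\qquad |u(b)|\le Ce^{-cb^d}\ \text{ for }b>\Lambda .
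\]
In each application the constants in the second bound will not depend on $C_0$, and $C_0$ is chosen after them.

\begin{lemma}\label{L:small}
If $u$ is $\varepsilon$-small, then $Ku\prec\varepsilon$ on $(-\infty,2\Lambda]$, $\|Ku\|\prec\varepsilon$, and $\|\one_{I^c}Ku\|\prec n^{-2}$.
\end{lemma}

\begin{proof}
The function $k(t)=\int_0^\infty h(t+b)e^{-cb^d/2}db$ belongs to $\HH$ and is at most $C(1+t_+)^d$. For large $C_0$,
\begin{equation}\label{E:far}
\int_\Lambda^\infty h(t+b)\,Ce^{-cb^d}db\le n^{-M-1}k(t).
\end{equation}
Hence $Ku(t)\prec\varepsilon H(t+\Lambda)+n^{-M-1}k(t)$. The first term vanishes for $t<-\Lambda$, and $\int_\Lambda^\infty H(t+\Lambda)^2D(t)\,dt\le n^{-4}$ for large $C_0$. All three claims follow.
\end{proof}

\section{The Fluctuations of the Prices}

In this section we work on $\EE$, and all bounds are uniform there. The source of the fluctuations is the function
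\begin{equation}\label{E:g}
g=G_x-G=K(\nu\circ G).
\end{equation}
Since $\nu\circ G$ is $n^{-1/2}$-small, $g\prec n^{-1/2}$ on $(-\infty,2\Lambda]$ and $\|g\|\prec n^{-1/2}$. Since $\sum_j(\xi_j-1)=0$, we also have
\begin{equation}\label{E:gpsi}
g=\frac1n\sum_j\psi_{x_j}\in\HH_0 .
\end{equation}
We first locate the prices by a maximum principle.

\begin{lemma}\label{L:apriori}
After a constant is added to $\beta$, we have $\max_j|\beta_j-x_j|\prec n^{-1/2}$.
\end{lemma}

\begin{proof}
The set $S=\{k:\xi_k>1\}$ has at least $n/3$ elements. Hence $G_x(t)\ge H(t+G^{-1}(1))/3$, and $e^{-G_x(t)}\le Ce^{-ct^d}$ for $t\ge0$. Write
\[
\tilde G_x(x_j)-\xi_j=\int h(t+x_j)\big(e^{-G_x(t)}-D(t)\big)dt .
\]
On $t\le\Lambda$ use the bound on $g$. On $t>\Lambda$ use \eqref{E:far} and $\xi_j\ge n^{-M}$. This gives
\begin{equation}\label{E:approx}
\tilde G_x(x_j)=\xi_j\big(1+O_\prec(n^{-1/2})\big).
\end{equation}

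Let $t_0=2-G^{-1}(1)$. We claim that, for every $j$,
\begin{equation}\label{E:mass}
\int_{t_0}^\Lambda h(t+x_j)e^{-G_x(t)}dt\ge(\log n)^{-C}\xi_j .
\end{equation}
If $x_j\le-t_0$, the integrand vanishes for $t<t_0$, and the claim follows from \eqref{E:approx} and \eqref{E:far}. Otherwise restrict the integral to $[t_0+1,t_0+2]$. There $e^{-G_x}\ge c$ and $t+x_j\in[1,2\Lambda]$. The claim follows because $h\ge(\log n)^{-C}$ on $[1,2\Lambda]$ and $\xi_j\le M\log n$.

Put $\delta_j=\beta_j-x_j$, and shift $\beta$ so that $\max_j\delta_j=-\min_j\delta_j=\Delta$. Let $\eta=(\log n)^{-C}\min(\Delta,1)$, with $C$ large.

Suppose first that $\delta_k\le0$ for at least half of the $k\in S$. We have $G_\beta(t-\Delta)\le G_x(t)$ for all $t$. For $t\in[t_0,\Lambda]$ and $k\in S$ we have $2\le t+x_k\le3\Lambda/2$, so the lower bound on $h$ improves this to $G_\beta(t-\Delta)\le G_x(t)-\eta$. Choose $j$ with $\delta_j=\Delta$. By \eqref{E:beta} and \eqref{E:mass},
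\[
\xi_j=\int h(t+x_j)e^{-G_\beta(t-\Delta)}dt\ge\tilde G_x(x_j)+\eta(\log n)^{-C}\xi_j .
\]

In the remaining case, $\delta_k\ge0$ for at least half of the $k\in S$. Then $G_\beta(t+\Delta)\ge G_x(t)+\eta\one_{[t_0,\Lambda]}(t)$. Choosing $j$ with $\delta_j=-\Delta$ gives
\[
\xi_j\le\tilde G_x(x_j)-\tfrac12\eta(\log n)^{-C}\xi_j .
\]
In both cases \eqref{E:approx} yields $\eta\prec n^{-1/2}$, and so $\Delta\prec n^{-1/2}$.
\end{proof}

Uniqueness for \eqref{E:MP} follows at once. If $G_1$ and $G_2$ are solutions, the lemma applies to both with the same $\beta$. So the oscillation of $G_1^{-1}-G_2^{-1}$ on $\{\xi_j\}$ tends to zero. These points become dense in $(0,\infty)$, and hence $G_2(t)=G_1(t+z)$ for some $z$. Substituting in \eqref{E:MP} gives $G_2(t)=G_1(t-z)$, so $z=0$.

We keep the normalization of Lemma \ref{L:apriori}. Then all $\beta_j\in I$, and $e^{-G_\beta(t)}\le Ce^{-ct^d}$ for $t\ge0$. Put
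\[
f=G_\beta-G,\qquad \tilde f=\tilde G_\beta-G .
\]

\begin{lemma}\label{L:linear}
Each of $f$ and $\tilde f$ is the image under $K$ of an $n^{-1/2}$-small function. Moreover
\[
\|\tilde f+Qf\|\prec n^{-1},\qquad \|(1-Q^2)f-g\|\prec n^{-3/4}.
\]
\end{lemma}

\begin{proof}
We have $G_x(t-\Delta)\le G_\beta(t)\le G_x(t+\Delta)$. Since $g\prec n^{-1/2}$ and $G'\prec1$ on $(-\infty,2\Lambda]$, it follows that $f\prec n^{-1/2}$ on $(-\infty,\Lambda]$. Thus $e^{-G_\beta}-D$ is $n^{-1/2}$-small, and $\tilde f=K(e^{-G_\beta}-D)$.

By \eqref{E:beta}, $\beta_j>b$ if and only if $\xi_j>\tilde G_\beta(b)$. Hence $f=K(N\circ\tilde G_\beta-D)$. The function $N\circ\tilde G_\beta-D$ is $n^{-1/2}$-small, by \eqref{E:good} and the bound on $\tilde f$ from Lemma \ref{L:small}.

These two representations and \eqref{E:g} give
\[
\tilde f+Qf=Ku_1,\qquad f-g+Q\tilde f=Ku_2,
\]
where
\[
u_1=D(e^{-f}-1+f),\qquad u_2=D(e^{-\tilde f}-1+\tilde f)+\nu\circ\tilde G_\beta-\nu\circ G .
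\]
For $b>\Lambda$ we have $|f(b)|+|\tilde f(b)|\le Cb^d$ and $N(G(b))=N(\tilde G_\beta(b))=0$. So both functions have the required tails. Thus $u_1$ is $n^{-1}$-small, and $u_2$ is $n^{-3/4}$-small by \eqref{E:good}. Since $(1-Q^2)f-g=Ku_2-QKu_1$, Lemma \ref{L:small} completes the proof.
\end{proof}

We can now expand the cost. Let $\Phi(y)=\int_0^yG^{-1}(z)\,dz$.

\begin{lemma}\label{L:value}
On $\EE$,
\[
\tau=L_d+\Big(\frac1n\sum_j\Phi(\xi_j)-\E\Phi(G(X))\Big)+\frac12\langle g,Bg\rangle+O_\prec(n^{-5/4}).
\]
\end{lemma}

\begin{proof}
Put $\Psi(b)=\int_{-\infty}^bG=\int H(t+b)D(t)\,dt$. Then $\int DG_\beta=\frac1n\sum_j\Psi(\beta_j)$. Also $\Phi(\xi_j)=\xi_jx_j-\Psi(x_j)$, so
\[
\xi_j\beta_j-\Psi(\beta_j)=\Phi(\xi_j)-\int_{x_j}^{\beta_j}(G(b)-\xi_j)\,db .
\]
Inserting $e^{-G_\beta}=D-Df+u_1$ in \eqref{E:beta}, we obtain the exact identity
\begin{equation}\label{E:exact}
\tau=\E X+\int GD+\frac1n\sum_j\Phi(\xi_j)+\int u_1-\frac1n\sum_j\int_{x_j}^{\beta_j}(G(b)-\xi_j)\,db .
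\end{equation}

We first identify the constant. We have
\[
\int GD=\E\Psi(X)=\frac{\E(X+X')_+^{d+1}}{d+1}.
\]
By symmetry, $2\E[XG(X)]=\E(X+X')_+^{d+1}$. Integrating \eqref{E:cov} gives $\E[XG(X)]-\E X=\int GD$. Therefore
\[
\E X+\int GD+\E\Phi(G(X))=\E X+\E[XG(X)]=d\int GD=L_d .
\]

Next, Taylor's formula on $I$ and the tail bounds outside $I$ give
\[
\int u_1=\tfrac12\|f\|^2+O_\prec(n^{-3/2}).
\]
A point $b$ lies between $x_j$ and $\beta_j$ exactly when $\xi_j$ lies between $G(b)$ and $\tilde G_\beta(b)$. So the last average in \eqref{E:exact} equals
\[
\int_I\int_{G(b)}^{\tilde G_\beta(b)}\big(N(y)-N(\tilde G_\beta(b))\big)\,dy\,db .
\]
Write $N(y)=e^{-y}+\nu(y)$. The exponential contributes $\frac12D(b)\tilde f(b)^2+O_\prec(n^{-3/2})$ to the inner integral. By \eqref{E:good}, $\nu$ contributes $O_\prec(n^{-1/2}n^{-3/4})$. In view of Lemmas \ref{L:small} and \ref{L:linear}, the double integral is $\frac12\|Qf\|^2+O_\prec(n^{-5/4})$.

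The last two terms of \eqref{E:exact} thus add up to $\frac12\langle f,(1-Q^2)f\rangle+O_\prec(n^{-5/4})$. Write $(1-Q^2)f=g+e$. Then $e\in\HH_0$ and $\|e\|\prec n^{-3/4}$, so
\[
\langle f,(1-Q^2)f\rangle=\langle g+e,B(g+e)\rangle=\langle g,Bg\rangle+O_\prec(n^{-5/4}).\qedhere
\]
\end{proof}

\section{The Identification of the Correction}

For Weibull costs it remains only to take expectations.

\begin{proof}[Proof of Theorem \ref{T:Weibull}]
We have $0\le\tau\le Cn^{1/d}$. The functions $|\Phi(y)|$ and $\|\psi_{G^{-1}(y)}\|$ are at most $C(1+y)^C$, and all moments of $\xi_1$ are bounded. So $\EE^c$ contributes $O(n^{-2})$ to the expectation of each term in Lemma \ref{L:value}.

Let $q(y)=y^2-4y+2$. The densities of $\xi_1$ and of $(\xi_1,\xi_2)$ are
\begin{gather*}
\Big(1-\frac1n\Big)\Big(1-\frac yn\Big)_+^{n-2}
=e^{-y}\Big[1-\frac{q(y)}{2n}+O\Big(\frac{(1+y)^4}{n^2}\Big)\Big],\\
\Big(1-\frac1n\Big)\Big(1-\frac2n\Big)\Big(1-\frac{y+z}n\Big)_+^{n-3}\\
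=e^{-y-z}\Big[1-\frac{q(y)+q(z)}{2n}-\frac{(y-1)(z-1)}n+O\Big(\frac{(1+y+z)^4}{n^2}\Big)\Big],
\end{gather*}
uniformly in $y,z\ge0$. Since $q(y)e^{-y}=(y^2e^{-y})''$, two integrations by parts give
\[
\E\Phi(\xi_1)-\E\Phi(G(X))=-\frac1{2n}\int_0^\infty y^2e^{-y}\,dG^{-1}(y)+O(n^{-2})=-\frac{\|G\|^2}{2n}+O(n^{-2}).
\]
By \eqref{E:orth}, the explicit terms of the second density contribute nothing to $\E\langle\psi_{x_1},B\psi_{x_2}\rangle$. This expectation is therefore $O(n^{-2})$, and \eqref{E:gpsi} gives
\[
\E\langle g,Bg\rangle=\frac1n\E\langle\psi_X,B\psi_X\rangle+O(n^{-2}).
\]
Finally $\langle G,G'\rangle=1$, so $\|G\|^2=\|\Pi G\|^2+\|G'\|^{-2}$. The theorem follows from \eqref{E:start} and Lemma \ref{L:value}.
\end{proof}

A general law is handled by using the Weibull prices on both sides of the duality.

\begin{proof}[Proof of Theorem \ref{T:general}]
Realize the costs as $\phi(W_j)$, where the $W_j$ are Weibull and $\phi$ is nondecreasing. The hypothesis gives $\phi(w)=w-(a/d+o(1))w^{1+s}$ as $w\downarrow0$. Put $\varepsilon=n^{-s/d}$ and
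\[
\phi_n(w)=n^{1/d}\phi(n^{-1/d}w)=w+\varepsilon\rho_n(w).
\]
Then $\rho_n(w)=(-a/d+o(1))w^{1+s}$ uniformly on $[0,4\Lambda]$.

Let $\tau_F$ be the analogue of $\tau$ for $F$. By Lemma \ref{L:exact} we must compute $\E\tau_F$. As $0\le\tau_F\le Cn^{1/d}$, we may ignore $\EE^c$. Fix $\xi\in\EE$; the probabilities below refer to $(w_j)$. Let $J$ minimize $w_j-\beta_j$, and let $J'$ minimize $\phi_n(w_j)-\beta_j$. Using the coupling given by $J$ for the upper bound, and \eqref{E:dual} for the lower bound, we get
\begin{equation}\label{E:sandwich}
\varepsilon\,\E\rho_n(w_{J'})\le\tau_F-\tau\le\varepsilon\,\E\rho_n(w_J).
\end{equation}

Let $\Omega=\{\min_jw_j\le\Lambda\}$, so that $\Pp(\Omega^c)=n^{-C_0}$. The contribution of $\Omega^c$ to either side is at most
\[
\sum_j\E\big[w_j+\phi_n(w_j)\big]\,\Pp\Big(\min_{k\ne j}w_k>\Lambda\Big)\le Cn^{1+1/d-C_0/2}\le n^{-2}.
\]
On $\Omega$ we have $w_J\le3\Lambda$ and $w_{J'}\le4\Lambda$. If also $J\ne J'$, the two smallest values of $w_j-\beta_j$ differ by at most $\eta=2\varepsilon\sup_{[0,4\Lambda]}|\rho_n|$. Given $J$ and the smallest value $t\le2\Lambda$, this has probability at most
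\[
G_\beta(t+\eta)-G_\beta(t)\prec\varepsilon^{\min(d,1)}.
\]
So the two sides of \eqref{E:sandwich} agree up to $o(\varepsilon)+O(n^{-2})$.

The density of $w_J$ is $h(y)\frac1n\sum_je^{-G_\beta(y-\beta_j)}$. The function $D$ is monotone and Lipschitz, and $e^{-G_\beta}-D\prec n^{-1/2}$ on $\R$. By Lemma \ref{L:apriori} and \eqref{E:good}, the average over $j$ is therefore $\Pp(X+X'>y)+O_\prec(n^{-1/2})$. Consequently
\[
\E[w_J^{1+s};\Omega]\longrightarrow\int_0^\infty y^{1+s}h(y)\Pp(X+X'>y)\,dy=d\mu_s ,
\]
uniformly on $\EE$. Thus $\tau_F=\tau-(a\mu_s+o(1))\varepsilon+O(n^{-2})$, and Theorem \ref{T:Weibull} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:R}]
For $d=1$ the solution is $G(t)=\log(1+e^t)$, and $\|G'\|^2=1/2$. Comparing Theorems \ref{T:Parisi} and \ref{T:Weibull} gives $\kappa_1=-1$. Hence $R_1=0$.

Now let $d\ge2$. In the rest of the proof, constants do not depend on $d$. Change variables by $t=\frac12+\frac ud$ and $X=\frac12+\frac Yd$, keeping the names $G,D,Q,\Pi,B,\psi$. The functions $H$ and $h$ are replaced by
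\[
H_d(x)=(1+x/d)_+^d,\qquad h_d=H_d' .
\]
Squared norms are multiplied by $d$, so the first formula of \eqref{E:kappa}, read in the new variables, gives $dR_d$. We use the elementary bounds
\[
H_2\le H_d\le e^x,\qquad h_d(x)\le e^{x/2}+e^x,\qquad |r_d(x)|\le x^2e^x,
\]
where $r_d(x)=d(H_d(x)-e^x)$. Note that $r_d(x)\to-x^2e^x/2$.

By \eqref{E:median} in the Appendix, $G(u)\ge H_2(u-C)/2$. So $D(u)\le Ce^{-cu_+^2}$, and then $G(u)=\E H_d(u+Y)\le Ce^u$. The laws of $Y$ are therefore tight. Any limit law has tail $\exp(-\lambda e^u)$, with $\lambda=\E e^Y=1/\lambda$. Hence $G$ and $G'$ converge to $e^u$, and $e^Y$ converges in law to a standard exponential variable $Z$. These bounds justify dominated convergence in all the limits below.

The kernel $h_d(u+v)\sqrt{D(u)D(v)}$ converges in Hilbert--Schmidt norm to the rank one projection associated with $e^u$. So the norm of $Q$ on $\HH_0$ tends to zero, and $\|B-1\|\to0$.

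Since $H_d(x)-h_d(x)=xh_d(x)/d$,
\[
d(G-G')(u)=\E\big[(u+Y)h_d(u+Y)\big]\longrightarrow e^u\big(u+\E[Z\log Z]\big).
\]
In the limit, $\Pi$ removes the multiples of $e^u$. Therefore
\begin{equation}\label{E:PiG}
d^2\|\Pi G\|^2\longrightarrow\min_{z\in\R}\int(u-z)^2e^{2u}e^{-e^u}du=(\log\Gamma)''(2)=\zeta(2)-1=:\sigma .
\end{equation}

Let $\Pi'$ be the projection, in $L^2$ of the law of $Y$, onto the orthogonal complement of $1$ and $G$. By \eqref{E:orth} and the fact that $\psi_v\in\HH_0$, the function $(u,v)\mapsto\psi_v(u)$ is the image under $\Pi\otimes\Pi'$ of
\[
H_d(u+v)=e^ue^v+r_d(u+v)/d .
\]
The first term contributes $o(1/d)$ in norm. Indeed $\|\Pi'e^v\|\to0$, because $G(v)\to e^v$. Also $\|\Pi e^u\|=O(1/d)$, by \eqref{E:PiG} and the identity $G(u)=e^u\E e^Y+\E r_d(u+Y)/d$.

In the limit of the second term, the projections annihilate $u^2e^{u+v}$ and $v^2e^{u+v}$, and only $-uve^{u+v}$ is left. Hence
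\[
d^2\,\E\|\psi_Y\|^2\longrightarrow\sigma\big(\operatorname{Var}(Z\log Z)-\operatorname{Cov}(Z\log Z,Z)^2\big).
\]
With $\gamma_1=\Gamma'(2)$ we have
\[
\E[Z\log Z]=\gamma_1,\quad \E[Z^2\log Z]=2\gamma_1+1,\quad \E[Z^2\log^2Z]=2\sigma+2\gamma_1^2+2\gamma_1 .
\]
So the bracket equals $2\sigma-1$. Together with \eqref{E:PiG}, this gives
\[
d^3R_d\longrightarrow\tfrac12\big(\sigma(2\sigma-1)-\sigma\big)=-\sigma(1-\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Apply Theorem \ref{T:general} with $s=d$ and $a=1/2$. For $d=1$ we have $L_1=\zeta(2)$ and $\kappa_1=-1$. The variable $X$ is then logistic, and $\Pp(X+X'>y)=-\frac{d}{dy}\frac{y}{e^y-1}$. Thus
\[
\mu_1=\int_0^\infty y^2\,\Pp(X+X'>y)\,dy=2\int_0^\infty\frac{y^2\,dy}{e^y-1}=4\zeta(3),
\]
which gives \eqref{E:PR}.
\end{proof}

\section{Appendix}

We construct a solution of \eqref{E:MP} for every $d>0$, starting from the truncated equation used in \cite{Wastlund,Salez}. The argument also gives the bound, uniform in $d$, which was needed for Theorem \ref{T:R}.

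\begin{lemma}
Equation \eqref{E:MP} has a solution. There is an absolute constant $C_1$ such that every solution satisfies
\begin{equation}\label{E:median}
G(t)\ge\tfrac12H(t+m)\quad\text{for all }t,\qquad
2^{-1/d}-\tfrac12C_1^{1/d}\le m\le\tfrac12C_1^{1/d},
\end{equation}
where $m$ is defined by $G(m)=\log2$. In particular $m=\frac12+O(1/d)$ as $d\to\infty$.
\end{lemma}

\begin{proof}
Fix a large $\theta$. Consider the continuous nondecreasing functions $G:[-\theta,\theta]\to[0,H(2\theta)]$ with $G(-\theta)=0$. Given such a $G$, let $D$ equal $1$ on $(-\infty,-\theta)$, $e^{-G}$ on $[-\theta,\theta)$, and $0$ on $[\theta,\infty)$. The map $G\mapsto KD$ is continuous and sends this convex set into an equicontinuous subset of itself. By Schauder's theorem it has a fixed point. Extending $G$ to $\R$ by the formula $G=KD$, we obtain
\[
G=KD,\qquad D(t)=e^{-G(t)}\one_{\{t<\theta\}} .
\]

The following estimates apply to this pair, and also to any solution of \eqref{E:MP}, with $\theta=\infty$. Since $D$ is a tail function, $G(t)\ge H(t+b)D(b)$ for all $t,b$. Taking $t=b$ gives
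\begin{equation}\label{E:diag}
H(2b)\le G(b)e^{G(b)}\qquad(b<\theta).
\end{equation}
For large $\theta$ there is therefore an $m<\theta$ with $G(m)=\log2$. We get $G(t)\ge H(t+m)/2$ and $H(2m)\le2\log2$.

Let $z=2^{-1/d}$, so that $H(z)=1/2$. Splitting the integral at $z$ and substituting $y=H(x)$,
\[
\log2=\int h(x)D(x-m)\,dx\le\frac12+\int_{1/2}^\infty\min\big(D(z-m),e^{-y/2}\big)\,dy .
\]
Since $\log2>1/2$, the number $D(z-m)$ is bounded below by a positive absolute constant. Hence $z-m<\theta$, and \eqref{E:diag} bounds $H(2z-2m)$ by an absolute constant. This proves \eqref{E:median}.

Finally let $\theta\to\infty$. By Helly's theorem, the functions $D$ converge pointwise along a subsequence. By \eqref{E:median} they are dominated by $\exp(-H(t-C)/2)$, with $C$ independent of $\theta$. Dominated convergence in $G=KD$ shows that the limit solves \eqref{E:MP}.
\end{proof}

\end{document}
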